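\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}[theorem]{Open Problem}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Run}{\textsc{Run}}
\newcommand{\Main}{\textsc{Main}}

\title{Stability of Linear Systems with a Single Threshold is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study discrete-time systems that apply one of two linear maps, according to the side of a hyperplane on which the state lies. Blondel and Tsitsiklis proved in 1999 that stability of such systems is NP-hard, and left its decidability open. We show that it is undecidable, already in a fixed dimension and when the two maps agree on the hyperplane. In fact, no algorithm can tell from integers $a_1,\dots,a_d$ whether all solutions of $x_n=\max(0,a_1x_{n-1}+\dots+a_dx_{n-d})$ tend to zero. In our instances, either every solution vanishes after finitely many steps, or some solution grows exponentially and continues to do so under disturbances. It follows that boundedness is undecidable under every rounding function of bounded effect, and that stationarity of censored autoregressions is undecidable.
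\end{abstract}

\section{Introduction}

A \emph{linear system} iterates a single matrix. Whether all its orbits tend to zero depends only on the eigenvalues, and can be decided in polynomial time. The smallest step beyond linearity is to cut the state space along one hyperplane and to use a different matrix on each side. This describes a linear plant with one switch, one one-sided actuator, or one rectifying neuron in its feedback loop.

Blondel and Tsitsiklis~\cite{BT99} showed that stability of these systems is NP-hard and left open whether it is decidable (see also their survey~\cite{BT00}). Undecidability was soon proved for systems with many regions~\cite{BBKPT01,BBKT01}, whose number grows with the machine being simulated. To our knowledge, the original question has remained open.

\begin{problem}[Two-Mode Stability]
Given $A_0,A_1\in\Q^{d\times d}$ and $c\in\Q^d$, consider the system
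\[
X_{n+1}=\begin{cases}A_1X_n&\text{if }c^\top X_n\ge0,\\ A_0X_n&\text{if }c^\top X_n<0.\end{cases}
\]
The \textbf{Two-Mode Stability Problem} asks whether $X_n\to0$ for every $X_0\in\R^d$.
\end{problem}

\paragraph{Main contributions.} Our results are as follows; Figure~\ref{fig:results} places them next to what was known.
\begin{enumerate}
\item Two-Mode Stability is undecidable in every sufficiently large fixed dimension. This holds even for the continuous systems given by a scalar recurrence
\begin{equation}\label{eq:rec}
x_n=\max(0,\;a_1x_{n-1}+\dots+a_dx_{n-d})
\end{equation}
with integer coefficients. For these, the problem is $\Sigma^0_1$-complete.

\item We show how to run a program with many thresholds on the single threshold of~\eqref{eq:rec}. Stability concerns \emph{all} initial states, so no clock or program counter can be assumed to be initialised. We choose the coefficients so that every solution locks on to a schedule by itself (Lemma~\ref{lem:lock}).

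\item The reduction withstands disturbances. This gives two further undecidable problems:
\begin{enumerate}
\item whether all solutions are bounded when each term is rounded, for any fixed rounding function of bounded effect;
\item whether the censored autoregression $x_n=\max(0,\sum_ka_kx_{n-k}+\xi_n)$, with Gaussian noise $\xi_n$, has a stationary distribution.
\end{enumerate}
\end{enumerate}

Our construction has two parallels in the work of Baier et al.~\cite{Baier20} on reachability in linear systems with rounding, from which we take the general idea that a simple nonlinearity lets a linear system compute. Their lower bound executes a cyclic list of instructions, each made of linear forms followed by a simple nonlinearity. We do the same with $\max(0,\cdot)$, and then compress the list into one scalar recurrence. Their upper bound finds a radius beyond which an expanding coordinate outruns every bounded error, and so never comes back. We use a similar point of no return to destroy all orbits that do not encode a computation (Lemma~\ref{lem:F}), and again to outrun rounding and noise (Section~\ref{sec:noise}).

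\begin{remark}
The exact notion of stability does not matter. Our positive instances are globally exponentially stable, and all their orbits reach zero. Our negative instances have unbounded orbits starting arbitrarily close to zero. Every property between these extremes is thus undecidable, including Lyapunov stability, global asymptotic stability, boundedness and mortality. By continuity, it is also irrelevant which matrix is used on the hyperplane.
\end{remark}

\begin{figure}[t]
\centering
\begin{tabular}{|l|l|l|}
\hline
System & Previously & This paper\\ \hline
One linear map & polynomial time & \\ \hline
Two half-spaces & NP-hard~\cite{BT99} & undecidable, Section~\ref{sec:main}\\ \hline
Two half-spaces, continuous & decidability open & $\Sigma^0_1$-complete, Section~\ref{sec:main}\\ \hline
The same, with rounding or noise & decidability open & undecidable, Section~\ref{sec:noise}\\ \hline
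Many regions & undecidable~\cite{BBKPT01,BBKT01} & \\ \hline
\end{tabular}
\caption{Deciding stability. With rounding this means boundedness, and with noise, stationarity.}
\label{fig:results}
\end{figure}

\subsection*{Related work}

Piecewise affine maps simulate Turing machines by storing stacks in the digits of real numbers~\cite{KCG94,SS95}. Blondel et al.~\cite{BBKPT01,BBKT01} turned such simulations into undecidability results for stability. In~\cite{BBKT01} they treat saturated systems, using Hooper's theorem on immortal configurations~\cite{Hooper66} and extra coordinates that eliminate invalid states. Section~\ref{sec:map} follows this plan. Korda~\cite{Korda22} obtains undecidability for linear systems controlled by networks of many rectifiers. The recursion in Section~\ref{sec:machine} is Hooper's idea (see also~\cite{KO08}). We give a version with its own proof, because we need one fixed machine and a run that tolerates errors.

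The closest result with a single branch is due to Ben-Amram, Genaim and Masud~\cite{BGM12}: termination is undecidable for integer loops whose update has two linear pieces. There, integrality and a polyhedral loop guard confine the control variables to legal values. Neither is available in our problem. In the other direction, Karimov, Ouaknine and Worrell~\cite{KOW26} recently proved that termination over the reals is decidable when the transition relation is a single convex polyhedron. The graph of~\eqref{eq:rec} is a union of two.

Single neurons with memory and a $0/1$ threshold are known to produce very long cycles and transients from suitably prepared states~\cite{CTT92,Ndoundam11}. Folding a network into one neuron with delays also appears in~\cite{Stelzer21}, where the weights vary with time. Our coefficients are constant, and all initial states must be accounted for. On the positive side, stability of continuous-time two-mode systems has been characterised in the plane~\cite{CHS03}. Sufficient conditions are known for stationarity of threshold and censored autoregressions~\cite{CT85,dJH11}.

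\section{Threshold recurrences}\label{sec:prelim}

We write $\norm{\cdot}$ for the maximum norm and $\norm{a}_1=\sum_k|a_k|$.

\paragraph{Solutions.}
A \emph{solution} of~\eqref{eq:rec} is a real sequence $(x_n)_{n\ge-d}$ satisfying the equation for all $n\ge0$. Its \emph{state} at time $n$ is $X_n=(x_{n-1},\dots,x_{n-d})^\top$, and we write $X_{n+1}=\Phi(X_n)$. This is a two-mode system: $c=a$, the matrix $A_0$ is the nilpotent shift, and $A_1$ is $A_0$ with its zero first row replaced by $a^\top$. The map $\Phi$ is positively homogeneous, and Lipschitz with constant $L=\max(1,\norm{a}_1)$.

\paragraph{Disturbances.}
A \emph{disturbed solution}, with disturbance $(\eta_n)_{n\ge0}$, satisfies
\[
x_n=\max(0,\;a_1x_{n-1}+\dots+a_dx_{n-d})+\eta_n .
\]
As in~\cite{Baier20}, a rounding function $[\cdot]\colon\R\to\R$ has \emph{bounded effect} if $\sup_x|x-[x]|<\infty$. Rounding every term with such a function produces a bounded disturbance.

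\begin{lemma}\label{lem:contract}
Suppose that all solutions of~\eqref{eq:rec} tend to zero. Then $\Phi$ is globally exponentially stable, and there are $T,C$ such that every disturbed solution satisfies, for all $n\ge 0$,
\[
\norm{X_{n+T}}\le\tfrac12\norm{X_n}+C\textstyle\sum_{i=n}^{n+T-1}|\eta_i|.
\]
\end{lemma}
\begin{proof}
Each $X$ on the unit sphere has a neighbourhood on which some iterate of $\Phi$ has norm below $1/2$. By compactness and homogeneity, there is $T_0$ such that every $X$ satisfies $\norm{\Phi^t(X)}\le\norm{X}/2$ for some $1\le t\le T_0$. Hence $\norm{\Phi^n(X)}\le L^{T_0}2^{-\lfloor n/T_0\rfloor}\norm{X}$. Choose $T$ so that this factor is at most $1/2$ for $n=T$, and put $C=L^T$.
\end{proof}

\section{Undecidability of stability}\label{sec:main}

Fix a $\Sigma^0_1$-complete set $K\subseteq\{0,1\}^*$. This section is devoted to the following reduction.

\begin{theorem}\label{thm:main}
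There are an integer $d$ and an algorithm that, given $w\in\{0,1\}^*$, computes $a\in\Z^d$ with the following properties.
\begin{enumerate}
\item[(i)] If $w\in K$, then every solution of~\eqref{eq:rec} is eventually zero.
\item[(ii)] If $w\notin K$, then $\norm{X_n}$ grows exponentially for some integer solution.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Two-Mode Stability is undecidable in every sufficiently large fixed dimension. For the recurrences~\eqref{eq:rec} it is $\Sigma^0_1$-complete.
\end{corollary}
\begin{proof}
Hardness is Theorem~\ref{thm:main}; to raise the dimension, append zero coefficients. By Lemma~\ref{lem:contract}, the recurrence is stable if and only if, for some $T$, we have $\norm{\Phi^T(X)}\le\norm{X}/2$ for all $X$. For each $T$ this is a sentence of linear real arithmetic, and hence decidable.
\end{proof}

We first show that one threshold can run a whole program. We then construct a machine that enumerates $K$ from every configuration, and finally encode this machine as a program.

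\subsection{Running a program on one threshold}\label{sec:serial}

\begin{definition}[Program]
A \emph{program} on variables $y_1,\dots,y_M$ is a matrix $\Omega\in\Z^{M\times M}$ with $\Omega_{uv}\Omega_{vu}=0$ for all $u,v$. A \emph{pass} executes the instructions
\[
y_u\leftarrow\max\bigl(0,\textstyle\sum_v\Omega_{uv}y_v\bigr)\qquad\text{for }u=1,\dots,M
\]
in order, each reading the latest values. A pass of the \emph{mirror program} executes
\[
y_u\leftarrow\max\bigl(0,\textstyle\sum_v\Omega_{vu}y_v\bigr)\qquad\text{for }u=M,\dots,1 .
\]
Either is \emph{mortal} if repeated passes take every nonnegative valuation to zero.
\end{definition}

The condition on $\Omega$ says that no variable reads itself and no two variables read each other.

We would like to store $y_u$ at the times congruent to $4^u$ modulo $N=4^{M+1}$. A delay then identifies both the variable being written and the variable being read. Let
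\[
G=\{4^1,\dots,4^M\}\subseteq\Z/N\Z .
\]
Two residues are \emph{compatible} if their difference lies in $G-G$. A \emph{template} is a set of the form $t+G$ or $t-G$. Any two elements of a template are compatible. We apply these terms to times by reducing them modulo $N$. The next lemma is proved in Appendix~\ref{app:main}.

\begin{lemma}\label{lem:template}
Every nonzero element of $G-G$ equals $4^u-4^v$ for exactly one pair $(u,v)$. Any three distinct, pairwise compatible residues lie in exactly one template, and this template contains every residue compatible with all three.
\end{lemma}

Let $W$ be one plus the sum of the positive entries of $\Omega$, and let $H\ge W^{3N+3}$ be an integer. The \emph{recurrence of $\Omega$} has order $d=6N$ and coefficients
\begin{equation}\label{eq:coeff}
a_k=\begin{cases}
-H&\text{if }k\bmod N\notin G-G,\\
\Omega_{uv}&\text{if }k<N\text{ and }k\equiv4^u-4^v\pmod N,\\
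0&\text{otherwise.}
\end{cases}
\end{equation}
Thus a positive term inhibits all incompatible times among the next $d$. The positive coefficients have delay less than $N$, and their sum is less than $W$.

\begin{lemma}\label{lem:exec}
Suppose that $n$ lies in a template $\Theta$, and that the $d$ preceding terms vanish outside $\Theta$. If $\Theta=t+G$, regard the term at a time congruent to $t+4^u$ as the new value of $y_u$. Then~\eqref{eq:rec} at time $n$ executes the next instruction of the program. If $\Theta=t-G$, the same holds with $t-4^u$ and the mirror program.
\end{lemma}
\begin{proof}
Let $n\equiv t+4^u$. A nonzero term $x_{n-k}$ has $n-k\equiv t+4^v$ for some $v$, so $k\equiv4^u-4^v$. If $k<N$, it is the latest value of $y_v$ and has coefficient $\Omega_{uv}$. Otherwise its coefficient is zero. For $t-G$ we get $k\equiv4^v-4^u$ instead, and the variables occur in decreasing order.
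\end{proof}

The inhibition caused by a term is proportional to its size, so a small term need not suppress anything. The proof below gets around this by tracing each positive term back to the terms that caused it.

\begin{lemma}[Locking]\label{lem:lock}
Every solution of the recurrence of $\Omega$ eventually vanishes outside a single template.
\end{lemma}
\begin{proof}
All terms $x_n$ with $n\ge0$ are nonnegative. Call $n$ \emph{active} if $x_n>0$. For an active $n\ge d$, let its \emph{parent} $p(n)$ be a time with the largest term among the times $n-k$ with $a_k>0$. The positive coefficients contribute at most $Wx_{p(n)}$ to the sum in~\eqref{eq:rec}. Hence $p(n)$ is active, $n-N<p(n)<n$, and
\begin{equation}\label{eq:parent}
x_n\le Wx_{p(n)} .
\end{equation}
A time $m\in[n-d,n)$ that is incompatible with $n$ contributes $-Hx_m$. Since $x_n>0$, we obtain
\begin{equation}\label{eq:block}
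m\in[n-d,n)\ \text{ and }\ Hx_m\ge Wx_{p(n)}\quad\Longrightarrow\quad m\text{ is compatible with }n .
\end{equation}

Let $n\ge d+2N$ be active. The times $n$, $p(n)$, $p^2(n)$ have distinct residues. For consecutive ones this holds because the delay is less than $N$. If $n\equiv p^2(n)$, the two delays would be congruent to $4^u-4^v$ and $4^v-4^u$, giving $\Omega_{uv}>0$ and $\Omega_{vu}>0$, which is excluded. The three times are also pairwise compatible. For consecutive ones this holds by~\eqref{eq:coeff}. For $n$ and $p^2(n)$ it follows from~\eqref{eq:block}, as $x_{p^2(n)}\ge x_{p(n)}/W$.

\emph{Acquiring a template.} Put $t=d+3N$, and let $x_m=P$ be the largest term with $m\in[t-N,t)$. If $P=0$, all later terms are zero and we are done. Otherwise $m,p(m),p^2(m)$ determine a template $\Theta$ by Lemma~\ref{lem:template}. They lie in $(t-3N,t)$, and their terms are at least $P/W^2$. Each term is at most $W$ times the maximum of the preceding $N$, so all terms in $[t-N,t+3N)$ are at most $W^{3N}P$. Now let $n\in[t,t+3N)$ be active. Since
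\[
H\cdot P/W^2\ \ge\ W\cdot W^{3N}P\ \ge\ Wx_{p(n)},
\]
\eqref{eq:block} shows that $n$ is compatible with $m,p(m),p^2(m)$. Hence $n\in\Theta$.

\emph{Keeping it.} Let $n\ge t+3N$ be active, and suppose that all active times in $[n-3N,n)$ lie in $\Theta$. Then $p(n),p^2(n),p^3(n)$ lie in $\Theta$ and have distinct residues. By~\eqref{eq:parent} their terms are at least $x_{p(n)}/W^2$. As $H\ge W^3$, all three are compatible with $n$ by~\eqref{eq:block}. Hence $n\in\Theta$, and the lemma follows by induction.
\end{proof}

\begin{proposition}\label{prop:serial}
\begin{enumerate}
\item[(a)] If a program and its mirror are both mortal, then every solution of its recurrence is eventually zero.
\item[(b)] For every run of the program from a nonnegative valuation, some solution vanishes outside $G$ and lists, at the times in $G$, the values assigned by the run.
\end{enumerate}
\end{proposition}
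\begin{proof}
Part (a) follows from Lemmas~\ref{lem:exec} and~\ref{lem:lock}. For (b), write the first six passes at the times of $G$ in $[-d,0)$, with zeros elsewhere. Inequality~\eqref{eq:parent} then holds for all active times from $-5N$ onwards, because these terms are produced by instructions that read the preceding $N-1$ terms. So the last paragraph of the previous proof applies to every $n\ge0$, with $\Theta=G$. Lemma~\ref{lem:exec} does the rest.
\end{proof}

Compatibility depends only on differences, so it cannot distinguish $G$ from $-G$. This is why the mirror program appears. We disable it with a gadget that transmits values in one direction only.

An \emph{expression} is built from variables by linear combinations and $\max$, without constant terms. Note that $\min$ and absolute values are expressible. The \emph{shape} of an expression is what remains when its coefficients are ignored.

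\begin{lemma}\label{lem:compile}
Let $F\colon\R_{\ge0}^r\to\R_{\ge0}^r$ be given by expressions with integer coefficients. One can compute a program, with distinguished variables $Y=(Y_1,\dots,Y_r)$, such that each pass replaces $Y$ by $F(Y)$ and the mirror program is mortal. The values assigned in a pass depend only on $Y$. The number of variables depends only on the shape of the expressions.
\end{lemma}
\begin{proof}
Use the following groups of instructions, in this order, where $i$ ranges over $1,\dots,r$.
\begin{enumerate}
\item $I_i\leftarrow\max(0,Y_i)$.
\item One variable for each occurrence of $\max$ in $F(I)$, innermost first, using the identity $\max(p,q)=q+\max(0,p-q)$.
\item $O_i\leftarrow\max(0,F_i(I))$, where $F_i(I)$ is now a linear combination of earlier variables.
\item $D_i\leftarrow\max(0,-O_i)$.
\item $Y_i\leftarrow\max(0,O_i+D_i)$.
\end{enumerate}
Only $I_i$ reads a later variable, namely $Y_i$, and $Y_i$ does not read $I_i$. So this is a program. A pass sets $D_i=0$ and $Y_i=O_i=F_i(I)$, as required.

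In the mirror program, each variable reads those that read it. A pass begins with $Y_i\leftarrow I_i$, then $D_i\leftarrow Y_i$, then $O_i\leftarrow\max(0,Y_i-D_i)=0$. The variables of groups 2 and 1 read only variables of groups 2 and 3 already updated in this pass, so they become zero too. After the next pass all variables are zero.
\end{proof}

\subsection{A machine that enumerates from every configuration}\label{sec:machine}

A \emph{stack machine} has a finite control and finitely many stacks, each holding an infinite sequence over a finite alphabet. Depending on its state and the top symbols, one step changes the state and, on each stack, pushes one symbol, pops one symbol, or does nothing. It never halts.

Stack machines simulate Turing machines. So we may fix a machine $U$ with two stacks $S_1,S_2$ that enumerates $K$ in the following sense. Started with the marker $\#$ on top of both stacks, $U$ never pushes or pops $\#$. A word $w\in\{0,1\}^*$ belongs to $K$ if and only if, at some time, the top symbols of $S_1$ are $\$w\#$. When the top symbols of $S_1$ have this form, we say that the machine \emph{displays} $w$.

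From an arbitrary configuration, $U$ need not do anything useful. The machine $\mathcal H$ of Algorithm~\ref{alg:H} repairs this by interrupting every simulation of $U$ with shorter, fresh simulations. It has three more stacks: $P_0$ and $P_1$ hold tokens $\bullet$, and $R$ holds return records.

A call pushes the return point and the current state of $U$ onto $R$ in one step, and a return pops them in one step. If the popped symbol is not such a record, control goes to $\Main$. The index $i$ is kept in the finite control, and a return from $\Run(i)$ into $\Run$ always resumes with index $1-i$.

\begin{algorithm}[t]
\DontPrintSemicolon
\SetKwProg{Proc}{procedure}{}{}
\Proc{$\Main$}{
 \lWhile{true}{call $\Run(0)$; push $\bullet$ on $P_0$}
}
\Proc{$\Run(i)$}{
 push $\#$ on $P_{1-i}$, $S_1$ and $S_2$; put $U$ in its initial state\;
 \While{the top of $P_i$ is $\bullet$}{
  pop $P_i$; perform one step of $U$\;
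  call $\Run(1-i)$; push $\bullet$ on $P_{1-i}$\;
 }
 \While{the top of $P_{1-i}$ is $\bullet$}{
  pop $P_{1-i}$; pop each of $S_1,S_2$ unless its top is $\#$\;
  call $\Run(1-i)$; push $\bullet$ on $P_i$\;
 }
 pop $P_{1-i}$, $S_1$ and $S_2$; return\;
}
\caption{The machine $\mathcal H$. It does not depend on $w$.}
\label{alg:H}
\end{algorithm}

The \emph{standard run} of $\mathcal H$ starts at $\Main$ with all stacks equal to $\#^\omega$. The next lemma is proved in Appendix~\ref{app:main}.

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[(a)] Every run of $\mathcal H$, from any configuration, displays every $w\in K$ using only symbols pushed during the run.
\item[(b)] The standard run displays only words of $K$, and never pops a symbol of its initial stacks.
\end{enumerate}
\end{lemma}

\subsection{Encoding the machine in a homogeneous map}\label{sec:map}

After adding dummy states or symbols, we may number both the states and the symbols of $\mathcal H$ by $1,\dots,g$, with $g\ge2$. Dummy states go to $\Main$. Put $B=20g$, and encode a stack $\sigma_0\sigma_1\dots$ (top first) as
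\[
\textstyle\sum_{i\ge0}\sigma_iB^{-i}\in[\sigma_0,\ \sigma_0+\tfrac1{19}] .
\]
A configuration becomes a vector $z=(z_0,\dots,z_5)$, where $z_0$ is the state and $z_1$ encodes $S_1$. Rounding $z$ to the nearest point of $J=\{1,\dots,g\}^6$ gives the state and the top symbols.

For $\alpha\in J$, the step that $\mathcal H$ takes on seeing $\alpha$ is an affine map $f_\alpha$. It sets $z_0$ to the next state. It sends each stack coordinate $z_i$ to $\sigma+z_i/B$ (push $\sigma$), to $B(z_i-\alpha_i)$ (pop), or to $z_i$. Call any $z\in\R^6$ \emph{readable} if $\norm{z-\alpha}\le1/3$ for some $\alpha\in J$, and write $[z]=\alpha$. Taking the outer maximum coordinatewise, define
\[
f(z)=\max_{\alpha\in J}\Bigl(f_\alpha(z)-2B(g+1)\max(0,\,3\norm{z-\alpha}-1)\Bigr).
\]
If $z$ is readable, then $f(z)=f_{[z]}(z)$. Indeed, $\norm{f_\alpha(z)}\le B(g+1)$ for every $\alpha$, and each $\alpha\ne[z]$ is penalised by at least $2B(g+1)$.

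The word $w$ enters only through a test. Write $\$w\#=\sigma_0\dots\sigma_{\ell-1}$, so that $\ell\ge2$, and put $\theta=\sum_{i<\ell}\sigma_iB^{-i}$. Define the \emph{error}
\[
E(z)=\max\Bigl(0,\;12\min_{\alpha\in J}\norm{z-\alpha}-3\Bigr)+\max\Bigl(0,\;2-\frac{B^\ell\,|z_1-\theta|}{g+1}\Bigr).
\]
Then $E(z)\ge1$ if $z$ is unreadable, and also if $|z_1-\theta|\le(g+1)B^{-\ell}$.

We now introduce a \emph{scale} $\lambda$ and an \emph{alarm} $e$. Replacing each constant term $c$ by $c\lambda$ turns $f$ and $E$ into expressions $\hat f(\lambda,Z)$ and $\hat E(\lambda,Z)\ge0$. For $\lambda>0$ these equal $\lambda f(Z/\lambda)$ and $\lambda E(Z/\lambda)$. Define $F\colon\R_{\ge0}^8\to\R_{\ge0}^8$ by $F(\lambda,e,Z)=\gamma\cdot(\lambda',e',Z')$, where
\begin{align*}
\lambda'&=\max\bigl(0,\ \min(\lambda,\ 3\lambda-e)\bigr),\\
e'&=\min\bigl(3\lambda,\ 2\max(0,e-\lambda)+3\hat E(\lambda,Z)\bigr),\\
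Z'&=\max\bigl(0,\ \min((g+1)\lambda,\ \hat f(\lambda,Z))\bigr)\quad\text{coordinatewise.}
\end{align*}
Denominators can be moved out through $\max$ and through linear combinations. So we can choose an integer $\gamma\ge8B$ for which $F$ is given by expressions with integer coefficients. Their shape does not depend on $w$.

The ratio $e/\lambda$ has a point of no return at $2$. Below it, the alarm has no influence on the simulation. Above it, the alarm grows until it annihilates the scale. Let $\hat z^{(0)},\hat z^{(1)},\dots$ encode the standard run.

\begin{lemma}\label{lem:F}
\begin{enumerate}
\item[(a)] If $w\in K$, then every orbit of $F$ reaches zero.
\item[(b)] If $w\notin K$, $\lambda>0$, $0\le e\le\lambda$ and $\norm{z-\hat z^{(t)}}\le B^{-\ell}$, then
\[
F(\lambda,e,\lambda z)=\gamma\lambda\cdot\bigl(1,\,0,\,f_{[\hat z^{(t)}]}(z)\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
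(a) If $\lambda=0$, then $F(\lambda,e,Z)=0$. So suppose that an orbit $(\lambda_t,e_t,Z^{(t)})$ has $\lambda_t>0$ for all $t$. Put $\rho_t=e_t/\lambda_t$ and $z^{(t)}=Z^{(t)}/\lambda_t$. We have $\rho_t<3$, since otherwise $\lambda_{t+1}=0$. As $\lambda'\le\lambda$, it follows that
\[
3>\rho_{t+1}\ge2\max(0,\rho_t-1)+3E(z^{(t)}).
\]
Hence $E(z^{(t)})<1$ for all $t$, and every $z^{(t)}$ is readable. Moreover $\rho_{t+1}-2\ge2(\rho_t-2)$. Since $\rho_t$ is bounded, this forces $\rho_t\le2$, and so $\lambda'=\lambda$ at every step. The coordinates of a readable vector lie strictly between $0$ and $g+1$, so the clipping in $Z'$ has no effect. Therefore $z^{(t+1)}=f_{[z^{(t)}]}(z^{(t)})$ for all $t$.

We claim that the vectors $[z^{(t)}]$ are the states and top symbols of a run of $\mathcal H$. A push of $\sigma$ produces $\sigma+z_i/B$, which rounds to $\sigma$, and the matching pop restores $z_i$ exactly. It thus suffices to fill each initial stack with its initial top symbol, followed by the symbols exposed by unmatched pops. Positions that are never exposed are filled arbitrarily.

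By Lemma~\ref{lem:H}(a), at some time $t$ this run displays $w$ with symbols that it has pushed. Then $z^{(t)}_1=\theta+B^{-\ell}z^{(\tau)}_1$ for some $\tau<t$, and $0<z^{(\tau)}_1<g+1$. So $E(z^{(t)})\ge1$, a contradiction.

(b) By Lemma~\ref{lem:H}(b), the top $\ell$ symbols of $S_1$ in the standard run differ from $\$w\#$. Considering the first difference gives
\[
|\hat z^{(t)}_1-\theta|\ge\tfrac{18}{19}B^{1-\ell}\ge18gB^{-\ell}.
\]
Hence $|z_1-\theta|\ge2(g+1)B^{-\ell}$. Also $z$ is within $1/4$ of $[\hat z^{(t)}]$. So $E(z)=0$, which gives $e'=0$, and clearly $\lambda'=\lambda$. Finally $f(z)=f_{[\hat z^{(t)}]}(z)$ is within $B^{1-\ell}\le1/B$ of $\hat z^{(t+1)}$, so it is not clipped.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $w$, construct $F$, compile it by Lemma~\ref{lem:compile}, and output the coefficients~\eqref{eq:coeff}. The number $M$ of variables, and hence $d=6\cdot4^{M+1}$, does not depend on $w$.

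If $w\in K$, the program is mortal by Lemma~\ref{lem:F}(a), and its mirror is mortal by Lemma~\ref{lem:compile}. Proposition~\ref{prop:serial}(a) gives (i).

If $w\notin K$, put $Y^*=(1,0,\hat z^{(0)})$. Lemma~\ref{lem:F}(b) gives $F^t(Y^*)=\gamma^t(1,0,\hat z^{(t)})$. By Proposition~\ref{prop:serial}(b), some solution contains the successive powers of $\gamma$, spaced $N$ steps apart. Its initial state is rational, so a positive multiple of it is an integer solution. This gives (ii).
\end{proof}

\begin{remark}[Certificates]
Every stable recurrence has a certificate, namely the time $T$ of Lemma~\ref{lem:contract}. By Corollary~\ref{cor:main}, no computable function of the coefficients bounds the least such $T$, even in a fixed dimension. The same applies to the degree of a polynomial Lyapunov function, and to the number of pieces of a piecewise linear one.
\end{remark}

\section{Rounding and noise}\label{sec:noise}

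The diverging solution above stores information in ever deeper digits, and popping a stack amplifies errors. One might therefore hope that rounding or noise would destroy the simulation and restore decidability. They do not. The scale grows by a factor of about $\gamma$ per pass, so new errors become relatively smaller faster than the stacks can amplify them.

\begin{theorem}\label{thm:robust}
The reduction of Theorem~\ref{thm:main} can be chosen so that, for each $w\notin K$, there is $X^*\in\R^d_{\ge0}$ with the following property. For every $\Delta>0$ and all sufficiently large $s$, every disturbed solution with
\[
\norm{X_0-sX^*}\le\Delta\qquad\text{and}\qquad|\eta_n|\le\Delta(n+1)\quad\text{for all }n\ge0
\]
satisfies $\norm{X_n}\to\infty$.
\end{theorem}

The main step is the corresponding statement for $F$.

\begin{lemma}\label{lem:tube}
Let $w\notin K$ and $\varepsilon=B^{-\ell}/(2g+4)$. Let $s>0$, and let $Y^{(t)}=(\lambda_t,e_t,Z^{(t)})$ be a finite or infinite sequence in $\R^8_{\ge0}$ with
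\[
Y^{(0)}=sY^*\qquad\text{and}\qquad\norm{Y^{(t+1)}-F(Y^{(t)})}\le\varepsilon s2^t .
\]
Then, throughout the sequence, $e_t\le\lambda_t$, $\norm{Y^{(t)}}\le(g+1)\lambda_t$ and $\frac12\gamma\lambda_t\le\lambda_{t+1}\le\frac32\gamma\lambda_t$.
\end{lemma}
\begin{proof}
Put $z^{(t)}=Z^{(t)}/\lambda_t$. We show by induction that $e_t\le\lambda_t$, that $\lambda_t\ge s(\gamma/2)^t$, and that $\norm{z^{(t)}-\hat z^{(t)}}\le B^{-\ell}$. The last of these gives the bound on $\norm{Y^{(t)}}$.

Assume these hold up to time $t$, and write $\alpha=[\hat z^{(t)}]$. By Lemma~\ref{lem:F}(b),
\[
Y^{(t+1)}=\gamma\lambda_t\bigl((1,0,f_\alpha(z^{(t)}))+\xi\bigr),\qquad\norm{\xi}\le\frac{\varepsilon s2^t}{\gamma\lambda_t}\le\varepsilon(4/\gamma)^{t+1}\le\tfrac12 .
\]
This gives the bounds on $\lambda_{t+1}$ and $e_{t+1}$. As $\norm{f_\alpha(z^{(t)})}\le g+1$, dividing by $\lambda_{t+1}$ shows that
\[
\norm{z^{(t+1)}-f_\alpha(z^{(t)})}\le(2g+4)\,\varepsilon\,(4/\gamma)^{t+1}=B^{-\ell}(4/\gamma)^{t+1}.
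\]

It remains to add up these errors. An error in the state coordinate is erased by the next step. An error in a stack coordinate is divided by $B$ at each push and multiplied by $B$ at each pop. By Lemma~\ref{lem:H}(b), the height $h_\tau$ of a stack above its initial content satisfies $0\le h_\tau\le\tau$. So an error introduced at time $\tau$ has been multiplied by $B^{h_\tau-h_{t+1}}\le B^\tau$ by time $t+1$. Since $\gamma\ge8B$,
\[
\norm{z^{(t+1)}-\hat z^{(t+1)}}\le B^{-\ell}\sum_{\tau\ge1}(4B/\gamma)^\tau\le B^{-\ell}.\qedhere
\]
\end{proof}

To deduce Theorem~\ref{thm:robust}, we must also check that disturbances cannot activate times outside the template. This is done in Appendix~\ref{app:noise}.

\begin{corollary}\label{cor:round}
Fix any rounding function $[\cdot]$ of bounded effect. It is undecidable, in a fixed dimension, whether all sequences satisfying $x_n=[\max(0,\sum_ka_kx_{n-k})]$ are bounded.
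\end{corollary}
\begin{proof}
These sequences are disturbed solutions with bounded disturbance. If $w\in K$, they are all bounded by Lemma~\ref{lem:contract}. If $w\notin K$, start from the coordinatewise rounding of $sX^*$ for large $s$, and apply Theorem~\ref{thm:robust}.
\end{proof}

\begin{corollary}\label{cor:tobit}
Let $\xi_0,\xi_1,\dots$ be independent standard Gaussians. It is undecidable, in a fixed dimension, whether the Markov chain $(X_n)$ on $\R^d_{\ge0}$ given by $x_n=\max(0,\sum_ka_kx_{n-k}+\xi_n)$ has a stationary distribution.
\end{corollary}
\begin{proof}
The sequence $(x_n)$ is a disturbed solution with $|\eta_n|\le|\xi_n|$. If $w\in K$, Lemma~\ref{lem:contract} gives $\sup_n\mathbb E\norm{X_n}<\infty$ from any fixed initial state. The chain is Feller, so it has a stationary distribution by the Krylov--Bogolyubov theorem.

If $w\notin K$, take $\Delta=1$ and $s$ as in Theorem~\ref{thm:robust}. From every initial state, $\norm{X_d-sX^*}\le1$ has positive probability. Independently, with positive probability $|\xi_{d+n}|\le n+1$ for all $n\ge0$. So $\norm{X_n}\to\infty$ with positive probability under every initial distribution. This is impossible if all $X_n$ have the same distribution.
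\end{proof}

\section{Discussion of open problems}

Our dimension is fixed but enormous, since we have made no attempt to economise on the machine or on the template.

\begin{openproblem}
What is the least order $d$ for which stability of~\eqref{eq:rec} is undecidable?
\end{openproblem}

Two neighbouring models are not covered by our method. The first has a single symmetric saturation, $X_{n+1}=AX_n+b\,\mathrm{sat}(c^\top X_n)$. Such a system is linear near the origin, whereas Lemma~\ref{lem:lock} needs the threshold to act at every scale. The second is the continuous-time system $\dot X=AX+b\max(0,c^\top X)$. Our construction relies on exact delays, which a finite-dimensional flow can only approximate.

\begin{openproblem}
Is global asymptotic stability decidable for either of these two models?
\end{openproblem}

\appendix

\section{Additional material for Section~\ref{sec:main}, Undecidability of stability}\label{app:main}

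\subsection{Templates}

\begin{proof}[Proof of Lemma~\ref{lem:template}]
A sum of at most three of the numbers $4^1,\dots,4^M$ is less than $N$, and its base-$4$ digits record the summands. So two such sums are congruent modulo $N$ only if they have the same multiset of summands. For sums of two terms this gives the first claim. We may therefore denote each nonzero residue compatible with $0$ by a pair $(u,v)$ with $u\ne v$, standing for $4^u-4^v$.

If $(u,v)$ and $(u',v')$ are compatible, then $u=u'$ or $v=v'$. Indeed, compatibility means that
\[
4^u+4^{v'}+4^j\equiv4^{u'}+4^v+4^i
\]
for some $i,j$, so $\{u,v',j\}=\{u',v,i\}$ as multisets. If $u\ne u'$ and $v\ne v'$, then neither $u$ nor $v'$ belongs to $\{u',v\}$. Both would have to be matched with the single element $i$, which is impossible.

Now take three distinct, pairwise compatible residues. Translations and negation preserve compatibility and permute the templates. So we may assume that the residues are $0$, $(u,v)$ and $(u',v)$, with $u\ne u'$. They lie in the template $\Theta=G-4^v$. Let $(i,j)$ be compatible with all three. If $j\ne v$, then $i=u$ and $i=u'$, a contradiction. So $(i,j)\in\Theta$.

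Finally, any template containing the three residues consists of residues compatible with them. It is therefore contained in $\Theta$, and equals $\Theta$ because both have $M$ elements.
\end{proof}

\subsection{The machine}

\begin{proof}[Proof of Lemma~\ref{lem:H}]
The \emph{budget} of a call to $\Run(i)$ is the number of consecutive tokens on top of $P_i$ when the call is made. It may be infinite.

\emph{Finite budgets.} We claim that a call with finite budget $n$ returns and leaves all stacks as it found them. Moreover, of the symbols present at the call, it pops only those $n$ tokens. We argue by induction on $n$.

The call first puts a marker on $P_{1-i}$. Its first loop therefore makes calls with budgets $0,\dots,n-1$, and its second loop makes calls with budgets $n-1,\dots,0$. By induction, none of these has a net effect. The first loop performs $n$ steps of $U$ above fresh markers, leaving at most $n$ symbols above each. The second loop removes these symbols and moves the tokens back. The last line removes the markers. This proves the claim.

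The same reasoning shows that any call with budget at least $n$, finite or infinite, performs the first $n$ steps of $U$ above fresh markers.

\emph{Part (b).} The calls made by $\Main$ in the standard run have budgets $0,1,2,\dots$, so no initial symbol is popped. At any time, the part of $S_1$ above its topmost marker is a bottom segment of a stack content reached by $U$. Every such segment was itself the whole content at some earlier step of $U$. So only words of $K$ are displayed.

\emph{Part (a).} It suffices to show that the budgets of the calls made during a run have no finite bound. Suppose that they are all at most $n$. Then each call returns with no net effect, and we may skip over these calls. The run never reaches $\Main$, whose calls have increasing budgets.

What remains is a succession of invocations of $\Run$ that were not called during the run. The first is entered at an arbitrary line, and each later one by a return. Each of them finishes, because the budgets of its calls strictly increase in the first loop and strictly decrease in the second. So there are infinitely many.

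When one of them, say $\Run(i)$, returns, let $m$ be the number of consecutive tokens on top of $P_i$. The next invocation is $\Run(1-i)$, resumed just after one of its two calls. Let $m'$ be the corresponding number, on $P_{1-i}$, when it returns in turn.
\begin{itemize}
\item Suppose it resumes in the first loop. It then adds at least one token to $P_i$, so its second loop begins with a call of budget at least $m$. That loop moves all these tokens to $P_{1-i}$.
\item Suppose it resumes in the second loop. It pushes a token on $P_{1-i}$. If $m\ge1$, its next call has budget $m-1$. It then goes on to move all $m$ tokens to $P_{1-i}$.
\end{itemize}
In both cases $m\le n+1$ and $m'\ge m+1$. This cannot hold for infinitely many successive invocations.
\end{proof}

\section{Additional material for Section~\ref{sec:noise}, Rounding and noise}\label{app:noise}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
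Let $\Omega$ be the program compiled from $F$, and put
\[
\kappa=(g+1)\bigl(1+\textstyle\sum_{u,v}|\Omega_{uv}|\bigr)^M+1 .
\]
An exact pass started from $Y$ with $\norm{Y}\le(g+1)\lambda$ assigns only values of at most $(\kappa-1)\lambda$. In~\eqref{eq:coeff} we take
\[
H=\max\bigl(W^{3N+3},\ 3\gamma(W\kappa+1)\bigr).
\]
This is computable from $w$, and Theorem~\ref{thm:main} continues to hold.

Shift time so that the initial terms occupy $[N-d,N)$, and call $[jN,(j+1)N)$ \emph{pass $j$}. Let $X^*$ hold, at the times $4^u$ of pass $0$, the values assigned by an exact pass started from $Y^*$. Let it be zero elsewhere.

Consider a disturbed solution as in the statement. The number $\Delta_j=\Delta N2^j$ bounds the initial errors and all disturbances up to the end of pass $j$. In particular, all terms up to that point are at least $-\Delta_j$. Put $Y^{(0)}=sY^*$, and let $Y^{(j+1)}$ be the positive part of the values that pass $j$ gives to the variables $Y$. Write $\lambda_j$ for the first coordinate of $Y^{(j)}$.

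We prove by induction on $n\ge N$ that
\begin{equation}\label{eq:quiet}
n\notin G\quad\Longrightarrow\quad\textstyle\sum_ka_kx_{n-k}\le0 .
\end{equation}
Let $n\notin G$ lie in pass $j\ge1$, and assume~\eqref{eq:quiet} for all earlier times.

\emph{The passes so far are almost exact.} An earlier term outside $G$ in pass $i$ is just a disturbance or an initial error, so its modulus is at most $\Delta_i$. By the computation in Lemma~\ref{lem:exec}, each instruction in pass $i\ge1$ has been executed with additive error at most $(1+\norm{a}_1)\Delta_i$. Instructions are Lipschitz. Hence there is $C\ge1$, depending only on $a$, such that every value assigned so far in a pass $i\le j$ is within $C\Delta_i$ of the value assigned by an exact pass from $Y^{(i)}$.

Take $s$ so large that $(C+\norm{a}_1)\Delta N\le\varepsilon s$, with $\varepsilon\le1/2$ as in Lemma~\ref{lem:tube}. This condition does not depend on $n$. Lemma~\ref{lem:tube} then applies to $Y^{(0)},\dots,Y^{(j)}$. It gives $\lambda_i\ge s2^i$, and so
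\[
(C+\norm{a}_1)\Delta_i\le\lambda_i/2\qquad\text{for }i\le j .
\]

\emph{Time $n$ is inhibited.} The $N$ terms before $n$ lie in passes $j-1$ and $j$, so they are at most $\kappa\lambda_j$. The positive coefficients thus contribute at most $W\kappa\lambda_j$ to the sum in~\eqref{eq:quiet}.

Consider the three variables $I_1,O_1,Y_1$ of Lemma~\ref{lem:compile}, which carry the scale. An exact pass from $Y^{(j-1)}$ gives them the values $\lambda_{j-1}$, $\gamma\lambda_{j-1}$ and $\gamma\lambda_{j-1}$. So in pass $j-1$ each received a value of at least $\lambda_{j-1}/2\ge\lambda_j/(3\gamma)$. By Lemma~\ref{lem:template}, one of the three corresponding times is incompatible with $n$. It lies within $2N\le d$ steps of $n$, so it contributes at most $-H\lambda_j/(3\gamma)$.

The remaining negative coefficients contribute at most $\norm{a}_1\Delta_j\le\lambda_j$. Altogether,
\[
\textstyle\sum_ka_kx_{n-k}\le\bigl(W\kappa+1-H/(3\gamma)\bigr)\lambda_j\le0 ,
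\]
which proves~\eqref{eq:quiet}.

Lemma~\ref{lem:tube} therefore applies to the whole sequence $(Y^{(j)})$, and $\lambda_j\ge s(\gamma/2)^j$ for all $j$. Every state contains the value of $Y_1$ from the last complete pass, so $\norm{X_n}\to\infty$.
\end{proof}

\end{document}
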